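\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\TT}{\mathbb T}\newcommand{\mc}{\mathcal}\newcommand{\mf}{\mathfrak}
\newcommand{\bU}{\mathbf U}\newcommand{\bV}{\mathbf V}\newcommand{\bQ}{\mathbf Q}
\newcommand{\bq}{\mathbf q}\newcommand{\ep}{\varepsilon}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Herm}{Herm}\DeclareMathOperator{\Tr}{Tr}
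\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Sel}{Sel}

\begin{document}
\title{Towers of Eisenstein series and the Bloch--Kato formula for odd symmetric powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be the self-dual twist of an odd symmetric power of the Galois representation of a modular form, or more generally the Galois representation of a regular algebraic cusp form of symplectic type on $GL_{2r}$. Suppose that the $L$-function of $V$ over an imaginary quadratic field is nonzero at its center. For ordinary primes $p$ satisfying explicit hypotheses, we prove that the valuation of the central value, divided by a canonical Petersson period, is the length of the Bloch--Kato Selmer group plus the Tamagawa exponents. We also prove the cyclotomic Iwasawa main conjecture, including the power of $p$.

The proof uses Eisenstein congruences on the groups $U(r+m,r+m)$ for many $m$ at once, followed by a patching argument. No Euler system is used.
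\end{abstract}
\tableofcontents

\section*{Introduction}
Take a newform $F$ of even weight and trivial character, without complex multiplication, and let $V$ be the Tate twist of $\Sym^{2r-1}(\rho_F)$ for which $V\cong V^\vee(1)$. Bloch and Kato \cite{BK} make two predictions about $L(V,s)$ at its center $s=0$. The first is that the order of vanishing is the rank of the Selmer group. For $r=2$, Mundy \cite{Mu} uses Eisenstein series on $G_2$ and Arthur's conjectures to construct a Selmer class when this order is odd. The second prediction is the analogue of the Birch--Swinnerton-Dyer formula. If $L(V,0)\ne0$, it says that this value, divided by a period, gives the exact order of the Selmer group.

We prove the $p$-part of such a formula for every $r\ge2$, over an imaginary quadratic field and with an automorphic period. The proof is not special to symmetric powers. So let $\pi$ be a regular algebraic, cuspidal, self-dual representation of $GL_{2r}(\A_\Q)$ of symplectic type, with $r\ge 2$. Let $V$ be its $p$-adic Galois representation, normalized by $L(V,s)=L(s+\frac12,\pi)$, and let $T\subset V$ be a stable lattice over a coefficient ring $O$ with uniformizer $\varpi$.

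Fix an imaginary quadratic field $K$ and a finite set $S$ of primes. We require that $S$ contain $2$, the primes ramified in $K$ or for $\pi$, and a prime $\ell_0>2r+1$ which splits in $K$ and is unramified for $\pi$. We also require that the places above $S$ generate the class group of $K$. The hypotheses on $p$ are these.
\begin{enumerate}[label=(H\arabic*)]
\item The prime $p\ge5$ lies outside $S$, splits in $K$, and does not divide $h_K(\ell_0-1)$.
\item At $p$ the representation $V$ is crystalline and has a stable full flag. The characters $\theta_1,\dots,\theta_{2r}$ of the flag, starting from the subrepresentation, have decreasing Hodge--Tate weights. We have $\bar\theta_i\ne1$ for $i>r$, and $\prod_{i\in I}\bar\theta_i\ne\bar\theta_1\cdots\bar\theta_r$ for each set $I\neq\{1,\dots,r\}$ of $r$ indices.
\item The representation $T/\varpi$ of $G_K$ is absolutely irreducible. The image of $G_{K(\mu_{p^\infty})}$ in $GL(T)$ contains $-1$ and a unipotent element $\tau$ with $T/(\tau-1)T\cong O$.
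\item Let $v$ be a place of $K$ above $S$, of norm $q_v$, let $\alpha$ be an eigenvalue of $\Frob_v$ on $V^{I_v}$, and let $0\le j\le2r$. If $\alpha q_v^j\equiv1\pmod\varpi$, then $\alpha q_v^j=1$.
\end{enumerate}

The period $\Omega$ is defined in Section \ref{ssperiod}. It is the Petersson product of two primitive holomorphic forms on $U(r,r)$ attached to $\pi$, divided by their congruence number. This is the usual generalization of Hida's canonical period. Let $c_v$ be the length of $H^1(I_v,T)_{\rm tors}^{\Frob_v}$, the Tamagawa exponent at $v$.

\begin{introthm}\label{thmA}
Assume (H1)--(H4) and $L(V/K,0)\ne0$. Then $H^1_f(K,V/T)$ has finite length, and
\[\ord_\varpi\frac{L(V/K,0)}{\Omega}=\length_O H^1_f(K,V/T)+\sum_{v\nmid p}c_v.\]
\end{introthm}

This is deduced from a main conjecture. Let $\Gamma$ be the Galois group of the cyclotomic $\Z_p$-extension of $K$, and put $\Lambda=O[[\Gamma]]$. Let $\mc L^S\in\Lambda$ be the $p$-adic $L$-function formed with the period $\Omega$ and without the Euler factors at $S$. Let $\Sel^S$ be Greenberg's Selmer group over this extension, with no condition at $S$. Both are defined in the text.

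\begin{introthm}\label{thmB}
Under the same hypotheses, the dual of $\Sel^S$ is a torsion $\Lambda$-module, and its characteristic ideal in $\Lambda$ is generated by $\mc L^S$.
\end{introthm}

\begin{introcor}\label{corC}
Let $F$ have weight $k\ge2$, let $V$ be the self-dual twist of $\Sym^{2r-1}(\rho_F)$, and suppose $L(V/K,0)\neq 0$. Let $p>r^2(k-1)+1$ be an ordinary prime for $F$ satisfying (H1) and (H4), such that the image of $\rho_F$ contains $SL_2(\Z_p)$. If $k=2$, assume $a_p(F)\not\equiv1\pmod\varpi$. Then Theorems \ref{thmA} and \ref{thmB} hold for $V$.
\end{introcor}

Condition (H4) and the condition on the image exclude only finitely many primes. Neither refers to the central value, so the results apply to primes dividing it.

These statements fall short of the full conjecture in three ways. They concern ordinary primes and analytic rank zero. They treat $V$ and its twist by the character of $K$ together. Finally, we do not prove that $\Omega$ agrees with Deligne's period up to a $p$-adic unit. Theorem \ref{thmA} reduces the $p$-part of the motivic formula to that period relation.

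For $r=1$, results of this kind follow from Kato's Euler system \cite{Kato} and the Eisenstein congruences of Skinner and Urban \cite{SU}. For the symmetric cube, Wang \cite{Wang} proves vanishing theorems for Selmer groups, and Loeffler and Zerbes \cite{LZ} prove one divisibility in the main conjecture after inverting $p$. In general rank, Skinner--Urban \cite{SUicm}, Bella\"iche--Chenevier \cite{BC} and Wan \cite{Wan} construct Selmer classes from a central zero. To obtain an exact formula by these methods one needs two further things: an Euler system, and the nonvanishing modulo $p$ of a Klingen Eisenstein family on $U(r+1,r+1)$. The introduction of \cite{Wan} explains the difficulty of the second; see also \cite{Ta}. We avoid both.

Section \ref{secforms} recalls the facts we need about $p$-adic forms. In Section \ref{sectower} we construct Eisenstein families on $U(r+m,r+m)$ for all $m\ge0$. The constant terms at height $m$ come from height $m-1$, as in Rallis's tower property for theta lifts \cite{Ra}. At height $0$ we find the $p$-adic $L$-function. For large $m$ the family is nonzero modulo $p$, because theta series span a large enough space of modular forms modulo $p$. So a divisor of the $p$-adic $L$-function forces a congruence with cusp forms at some height, although we do not know which.

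In Section \ref{secgal} we bound these congruences by the method of Ribet and Wiles \cite{Wi}, in the language of \cite{BC,Ch,WE}. The resulting bound is crude: it has an unspecified exponent and involves many unwanted Selmer groups. However, it is uniform in twists by tame characters of $p$-power order.

Section \ref{secpatch} turns this uniform bound into an equality. We patch the tame twists using Sweeting's ultraprimes \cite{Sw}, and add primes that lower the Selmer rank as in \cite{MR}. Comparing the Euler factors at the new primes determines all exponents, and the functional equation removes the unwanted groups. Measures on tame characters appear in \cite{KN}, and tame deformations are also used in the recent work on elliptic curves described in \cite{Notes}.

\section*{Notation and conventions}
Fix an isomorphism $\mathbb C\cong\mathbb C_p$. We take $O$ to be the ring of integers of a large finite extension of the completion of $\Q_p^{\rm ur}$, with $\ord_\varpi\varpi=1$. Duals of discrete modules are Matlis duals.

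Frobenius elements are geometric and correspond to uniformizers, and we identify Galois characters with idele class characters. The cyclotomic character $\ep$ has Hodge--Tate weight $1$. Thus $\theta_i$ has positive weight exactly when $i\le r$. Let $T^+\subset T$ be the step of rank $r$ in the flag, and put $T^-=T/T^+$.

Let $\eta$ be the quadratic character of $K$. Put $K_p=K\otimes\Q_p$ and $O_p=O_K\otimes\Z_p$, and write $a^*$ for the conjugate transpose of a matrix. For $\chi$ unramified at $v\nmid p$, put
\[P_v(\chi)=\det(1-\chi(\Frob_v)\Frob_v\mid V^{I_v}),\qquad P_S=\prod_{v|S}P_v.\]
By purity \cite{Ca}, the eigenvalues on $V^{I_v}$ have absolute value $q_v^{-w/2}$ with $1\le w\le2r$. The crystalline eigenvalues at $p$ have absolute value $p^{-1/2}$.

The letter $Q$ denotes a finite set of primes $q\notin S$ which split in $K$ and are $1$ modulo $p$. Put $\Sigma=S\cup Q\cup\{p\}$. By (H1), the maximal abelian $p$-extension of $K$ unramified outside $Q$ has group $\Delta_Q=\prod_{\mf q|Q}(O_K/\mf q)^\times\otimes\Z_p$. Put $\Lambda_Q=\Lambda[\Delta_Q]$, with maximal ideal $\mf m$. Let $\psi:G_K\to\Lambda_Q^\times$ be the tautological character and $\nu$ its restriction to $\A_\Q^\times$. Choose generators $1+t_{\mf q}$ of the factors of $\Delta_Q$, compatibly with conjugation. The involution $\iota$ sends $\psi$ to $\psi^{-1}$.

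For a set $\mc X$ of characters of $\Delta_Q$, let $\Lambda_{\mc X}$ be the image of $\Lambda_Q$ in $\prod_{\chi\in\mc X}\Lambda[\chi]$. It is reduced, and finite free over $\Lambda$.

\section{Hermitian modular forms}\label{secforms}
\subsection{Background on the Igusa tower}
Let $G_g=U(g,g)$ be the quasi-split unitary group for $K/\Q$. Its Siegel parabolic $P$ consists of the elements $n(x)m(a)$, with $x$ Hermitian and $m(a)=\diag(a,a^{*-1})$. Put $M_g=GL_g(O_p)$.

At a neat tame level, let $\mc V_g$ be the $O$-module of $p$-adic modular forms, that is, of functions on the full Igusa tower. Let $\mc S_g\subset\mc V_g$ be the cusp forms. A form has Fourier coefficients indexed by $(\beta,\gamma)$, with $\beta\in\Herm_g(\Q)$ semipositive and $\gamma\in G_g(\A_f^p)\times M_g$. We call a coefficient \emph{singular} if $\det\beta=0$.

A classical form of scalar weight $2k$ belongs to $\mc V_g$ if it is invariant under $n(\Herm_g(\Z_p))$ and these coefficients lie in $O$. For $a\in GL_g(K_p)$ with integral entries there is an operator $\bU_a$ on $\mc V_g$. On such a classical form it is
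\[\bU_a=N_{K/\Q}(\det a)^k\int_{\Herm_g(\Z_p)}n(x)m(a)\,dx.\]

We use the following known facts. The first two follow from the $q$-expansion principle and the vanishing of the higher cohomology of cuspidal automorphic sheaves on the ordinary locus \cite{Hi,Lan,HLTT}. The third is Serre--Tate theory \cite{Katz}. The fourth is \cite[Corollary 1.3]{HLTT}, together with weak admissibility.
\begin{enumerate}[label=(F\arabic*)]
\item An element of $\mc V_g/\varpi$ is zero if all its coefficients vanish. It lies in $\mc S_g/\varpi$ if its singular coefficients vanish.
\item The smooth $M_g$-module $\mc S_g/\varpi$ is injective. For any $k_0$, the components of classical vector-valued cusp forms of level prime to $p$, whose weights have all entries at least $k_0$, span a dense subspace of $\mc S_g[1/p]$.
\item Each finite layer of the tower modulo $\varpi$ has an endomorphism $\bV$, equal to Frobenius up to an isomorphism, which raises Serre--Tate coordinates to the $p$th power. The operator $\bU=\bU_{(p,1)}$ is its normalized trace. Thus $\bU(a\bV b)=\bU(a)b$ and $\bU\bV=1$, and away from the boundary $\bU$ generates the dual of $\bV_*\mc O$.
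\item A classical eigenform as in (F2), with $k_0\ge g$, has a semisimple representation $\rho:G_K\to GL_{2g}(\overline\Q_p)$ with $\rho^c\cong\rho^\vee(1)$. It is compatible, up to semisimplification, with the local Langlands correspondence at split and at unramified primes. Suppose the scalar operators $\bU_z$ have unit eigenvalues $\delta(z)$ on a $p$-stabilization. Then for $v|p$ there is a subrepresentation $\rho_v^+\subset\rho|_{G_v}$ of dimension $g$, with all weights greater than $k_0-g$, and
\[\delta|_{K_v^\times}=\ep^{g(g-1)/2}\det\rho_v^+.\]
\end{enumerate}

\subsection{The period}\label{ssperiod}
By \cite{Mok} (see \cite{HD} for the last input to that work), $\pi_K$ descends to a cuspidal representation of $G_r$ which is a holomorphic discrete series at infinity. Let $\kappa$ be its weight. Choose a neat tame level $U$ at which it has fixed vectors, with $U_\ell$ a pro-$\ell$ group for $\ell\in S$ and hyperspecial otherwise.

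Let $B_0\subset M_r$ be the upper triangular subgroup and $N_0$ its unipotent radical. Let $\mc S[\kappa]$ be the $\kappa$-eigenspace of $B_0$ in $\mc S_r$ at level $U$. On it we have Hida's operators $\sum_{n\in N_0/tN_0t^{-1}}n\bU_t$, for $t$ diagonal, integral and dominant. Its ordinary part is finite free over $O$ \cite{Hi}, and by (H2) it contains the eigensystem of $\pi_K$. So we can fix a surjection
\[\lambda:\mc S[\kappa]\to O\]
which is an eigenvector, with this eigensystem, for Hida's operators and the Hecke operators outside $S\cup\{p\}$.

Let $\{\cdot,\cdot\}$ be the pairing on classical ordinary forms of weight $\kappa$ which occurs in the doubling method. It is the Petersson product, made bilinear by the antiholomorphic involution and twisted by the Atkin--Lehner operator at $p$. We include in it the archimedean and volume constants of Theorem \ref{thmdoubling} below, which depend only on $K$, $\kappa$, $U$ and $p$.

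Define the classical form $\mc F_\lambda$ by $\{\mc F_\lambda,\cdot\}=\lambda$. Define $\Omega$, up to a unit, by requiring $\mc F=\Omega\mc F_\lambda$ to be integral and nonzero modulo $\varpi$. Thus
\[\Omega=\{\mc F,\mc F'\}/\lambda(\mc F')\]
for any classical ordinary $\mc F'$ with $\lambda(\mc F')\ne0$. When $\mc F'$ is a primitive eigenform, $\lambda(\mc F')$ is the congruence number. We show in Section \ref{ssproof} that $\mc F_\lambda\ne0$. Until then, if $\mc F_\lambda=0$, all $p$-adic $L$-functions are understood to be zero.

\section{The Eisenstein tower}\label{sectower}
\subsection{Siegel Eisenstein families}
Let $R=\Lambda_{\mc X}$. A \emph{section} on $G_N$ is a family $f=(f_\ell)_{\ell\in S\cup Q}$ of smooth functions $G_N(\Q_\ell)\to R$ with
\[f_\ell(n(x)m(a)\gamma)=(\psi\ep^r)(\det a)f_\ell(\gamma).\]
For $\det\beta\neq 0$, let $W_\beta(\gamma;f_\ell)$ be the Whittaker integral. It is a finite sum, and lies in $R$. For $\ell\notin\Sigma$ we use the spherical section and normalize $W_\beta$ to be the polynomial part of the Siegel series.

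\begin{proposition}\label{propsiegel}
For a section $f$ and $\Psi\in C_c(\Herm_N(\Q_p),R)$ there is an $R$-adic Eisenstein series $E_N(f,\Psi)$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For $\beta>0$ and $\gamma\in G_N(\A_f^p)$, its coefficient is
\[(\nu\ep^{2r-N})_p(\det\beta)\,\Psi(\beta)\prod_{\ell\ne p}W_\beta(\gamma_\ell;f_\ell).\]
\item Its image under Siegel's operator is $A_NE_{N-1}(f|_{G_{N-1}},\Psi|_{\Herm_{N-1}})$, with $A_N\in\Lambda_Q$.
\item Translation by $m(a)$, for $a\in GL_N(K_p)$ and normalized as in $\bU_a$, replaces $\Psi(\beta)$ by $(\psi\ep^r)(\det a)\Psi(a^*\beta a)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By continuity we may take $\Psi$ locally constant. Specialize $\psi$ to $\chi\ep^{k-r}$, with $\chi\in\mc X$, $k>N$ and $k\equiv r\pmod{p-1}$. Let $\chi_0$ be the restriction of $\chi$ to $\A_\Q^\times$.

In the opposite induced representation at $p$, let $f^\Psi$ be the section supported on the big cell whose Whittaker integrals are $\Psi(\beta)$. With $M$ the standard intertwining operator, put
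\[f_p=\prod_{i=1}^N\gamma_p(i-2k,\chi_0^{-1})\cdot Mf^\Psi.\]
The local functional equation \cite{KS,LR} gives, up to a fixed sign,
\[W_\beta(1;f_p)=\chi_{0,p}(\det\beta)|\det\beta|_p^{2k-N}\Psi(\beta).\]
Form the convergent holomorphic Eisenstein series of weight $2k$ with these sections. Multiply it by $\prod_{i=0}^{N-1}L^\Sigma(2k-i,\chi_0\eta^i)$ and divide by the archimedean constant. Then Shimura's formulas \cite[\S\S18--19]{Sh} give (a), and (c) follows from (a).

In the range of convergence, Siegel's operator restricts sections. Integrating first over the last row and column shows that $Mf^\Psi$ restricts to $Mf^{\Psi|}$. This proves (b), where $A_N$ is a fixed unit times
\[\Gamma(n)(2\pi i)^{-n}\gamma_p(1-n,\chi_0^{-1})L^\Sigma(n,\chi_0\eta^{N-1}),\qquad n=2k-N+1.\]
These numbers are the moments of a Bernoulli measure, which has no pole because the Euler factors at $S$ are omitted. So they come from an element of $\Lambda_Q$. By induction on $N$, all coefficients are interpolated by elements of $R$.
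\end{proof}

\subsection{Pullbacks}
Let $m\ge0$, $g=r+m$ and $N=g+r$, and embed $G_g\times G_r$ in $G_N$ blockwise. A \emph{datum of height $m$} is a pair $(f,\varphi)$ as follows.
\begin{itemize}
\item The section $f_\ell$ is invariant under $1\times U_\ell$ for $\ell\in S$. For $q\in Q$, the section $f_q$ transforms by $\psi\circ\det$ under $1\times G_r(\Z_q)$.
\item The function $\varphi:M_{g\times r}(K_p)\to R$ is continuous, with compact support in the matrices of rank $r$. For $b\in B_0$ it satisfies $\varphi(Xb)=\kappa(b)(\psi\ep^r)(\overline{\det b})^{-1}\varphi(X)$.
\end{itemize}
Let $\Psi\sm{A&X\\X^*&B}$ be $\varphi(X)$ if $A$ and $B$ are integral, and zero otherwise. Let $\mc E(f,\varphi)\in\mc V_g\hat\otimes\mc V_r\hat\otimes R$ be the restriction of $E_N(f,\Psi)$, multiplied by $(\psi\circ\det)^{-1}$ in the second variable. This makes sense without the equivariance conditions too. Proposition \ref{propsiegel} (c) gives
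\begin{equation}\label{eqU}
\begin{split}
\bU_a^{(1)}\mc E(f,\varphi)&=(\psi\ep^r)(\det a)\,\mc E(f,\varphi(a^*X)),\\
\bU_b^{(2)}\mc E(f,\varphi)&=(\psi\ep^r)(\overline{\det b})\,\mc E(f,\varphi(Xb)).
\end{split}
\end{equation}
In particular, a datum gives a form of weight $\kappa$ in the second variable.

From now on assume that $Q\ne\emptyset$ and that every $\chi\in\mc X$ is ramified at every $\mf q|Q$. View $P\backslash G_N$ as the variety of Lagrangians in the sum $Y_1\oplus Y_2$ of the spaces defining $G_g$ and $G_r$.

\begin{lemma}\label{lemsupport}
For $q\in Q$, the section $f_q$ of a datum vanishes at each Lagrangian meeting $Y_2$ nontrivially. Hence $\mc E(f,\varphi)$ is cuspidal in the second variable. If $m=0$, then $f_q$ has compact support in the open orbit of $G_r\times G_r$.
\end{lemma}

\begin{proof}
The stabilizer in $G_r$ of such a Lagrangian contains the general linear group of the intersection. By the Iwasawa decomposition, we may assume that a maximal compact subgroup of this group lies in $G_r(\Z_q)$. An element $a$ of it multiplies the value of $f_q$ both by $\psi(\det a)$ and by $\psi(\det a/\overline{\det a})$. So the value is zero.

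By Proposition \ref{propsiegel} (b), the coefficients which are singular in the second variable depend only on such values. If $m=0$, these Lagrangians form the complement of the open orbit.
\end{proof}

We can therefore put
\[\mc K_m(f,\varphi)=(1\otimes\lambda)\mc E(f,\varphi)\in\mc V_g\hat\otimes R.\]
Let $\mf a_m\subset R$ be the ideal generated by all coefficients of all the $\mc K_m(f,\varphi)$. Put
\[\psi_j=\psi\ep^{-j},\qquad\psi_j'=(\psi^c)^{-1}\ep^{j+1},\qquad
\rho_m=\bigoplus_{j=0}^{m-1}\psi_j\oplus T\oplus\bigoplus_{j=0}^{m-1}\psi_j'.\]

\begin{proposition}\label{proptower}
Let $m\ge1$.
\begin{enumerate}[label=(\alph*)]
\item The form $\mc K_m(f,\varphi)$ is an eigenform outside $\Sigma$, with the eigenvalues of $\rho_m$. The scalar operators $\bU_z$ act on it by $\ep^{g(g-1)/2}\det T^+\prod_j\psi_j$.
\item Its singular coefficients lie in $\mf a_{m-1}$.
\end{enumerate}
\end{proposition}

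\begin{proof}
A section is determined by its restriction to the open orbit of $G_g\times G_r$. The functions on this orbit form the representation induced, from the parabolic with Levi $GL_m\times G_r$, by $(\psi\ep^r)\circ\det$ and the regular representation of $G_r$. The Satake parameters of this induction give the first assertion. By \eqref{eqU}, we have $\bU_z^{(1)}=(\psi\ep^r)(z)^m\bU_{\bar z}^{(2)}$ on $\mc E(f,\varphi)$. The eigenvalue of $\lambda$ is $\ep^{r(r-1)/2}\det T^+$, and the second assertion follows.

For (b), let $A$ be singular. An element of $GL_g(O_K\otimes\Z_{(p)})$ makes one row and column of $A$ vanish, at the cost of translating the datum. Semipositivity of $\sm{A&X\\X^*&B}$ then forces the same row of $X$ to vanish. The restriction of a datum of height $m$ is a datum of height $m-1$, so Proposition \ref{propsiegel} (b) applies. Translates outside $\Sigma$ are handled by the Iwasawa decomposition.
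\end{proof}

\subsection{The bottom of the tower}
Let $N_0^-\subset M_r$ be the lower unipotent subgroup. Let $\varphi_0$ be the test function of height $0$ supported on $N_0^-B_0$ and equal to $1$ on $N_0^-$. Write $Z_\ell(f_\ell)$ for the local doubling integral, viewed as an operator, where $U_\ell$ has volume $1$.

The next theorem is the doubling formula at the center. The integral at $p$ is computed in \cite[\S4.3]{EHLS}, and the nonzero archimedean integral in \cite{EL}. Since the global integral is an Euler product, the sections at $S\cup Q$ may be arbitrary. In \cite{EHLS} the Fourier expansion is supported on $\beta$ invertible at $p$. The other terms are killed by $\bU^{(2)}$, and hence by $\lambda$.

\begin{theorem}[\cite{EHLS,EL}]\label{thmdoubling}
At a character $\chi$ of finite order, $\mc K_0(f,\varphi_0)$ specializes to
\[\prod_{v|p}\gamma_v(0,V^+\otimes\chi)^{-1}\cdot L^\Sigma(V\otimes\chi/K,0)\cdot\prod_{\ell\in S\cup Q}Z_\ell(f_\ell)\,\mc F_\lambda,\]
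up to the value of $\chi$ at a fixed idele, which we suppress.
\end{theorem}

Let $f_\ell^{\rm op}$ be the section supported in the open orbit, identified with $G_r(\Q_\ell)$, and equal there to the characteristic function of $U_\ell$. Then $Z_\ell(f_\ell^{\rm op})=1$. For these sections the pullback is cuspidal for any $Q$ and $\mc X$. So $\mc K_0(f^{\rm op},\varphi_0)=\mc L_Q\mc F$, where $\mc L_Q\in\Lambda_Q$ satisfies
\begin{equation}\label{eqinterp}
\mc L_Q(\chi)=\prod_{v|p}\gamma_v(0,V^+\otimes\chi)^{-1}\,\frac{L^\Sigma(V\otimes\chi/K,0)}{\Omega}.
\end{equation}
We put $\mc L^S=\mc L_\emptyset$. The image of $\mc L_{Q\cup\{q\}}$ in $\Lambda_Q$ is $P_{\mf q}(\psi)P_{\bar{\mf q}}(\psi)\mc L_Q$. Tame Gauss sums are units of $\Lambda_Q$, so the complex functional equation gives
\begin{equation}\label{eqFE}
\prod_{\mf q|Q}t_{\mf q}\cdot\big(\mc L_QP_S(\psi^{-1})-w\,\mc L_Q^\iota P_S(\psi)\big)=0,\qquad w\in\Lambda_Q^\times.
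\end{equation}

\begin{proposition}\label{propbottom}
We have $P_S(\psi)\,\mf a_0\subset\mc L_QR$.
\end{proposition}

\begin{proof}
First take $\varphi=\varphi_0$. For $q\in Q$, Lemma \ref{lemsupport} shows that $Z_q(f_q)$ is a finite $R$-linear combination of translations.

For $\ell\in S$, let the unramified inducing character vary. Then $Z_\ell(f_\ell)\mc F$ is a Laurent series whose coefficients are integral combinations of translates of $\mc F$. After multiplication by $\prod_{v|\ell}P_v$ it becomes a Laurent polynomial \cite{LR,Ya}. Translation away from $p$ preserves integrality, so Theorem \ref{thmdoubling} proves the claim for $\varphi_0$.

Now consider the set of $\varphi$ for which the claim holds. It is a closed submodule. By \eqref{eqU}, scalars in $K_p^\times$ act on $\mc K_0(f,\varphi)$ through units, and the set is stable under left translation by $GL_r(K_p)$.

For dominant $t$, let $\varphi_t$ be the restriction of $\varphi_0$ to $(t^{-1}N_0^-t)B_0$. Then $\sum_{n\in N_0/tN_0t^{-1}}\varphi_t(Xnt)$ is a left translate of $\varphi_0$. Since $\lambda$ is ordinary, the set contains $\varphi_t$. The left translates of the $\varphi_t$ span a dense submodule.
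\end{proof}

\subsection{The top of the tower}
Fix $t\geq 1$ and a tame level $U'\subset U$ which differs from $U$ only at $S$. Let $\mc A$ be the ring of functions modulo $\varpi$ on the Igusa variety for $G_r$ of level $(U',p^t)$. Its spectrum is the minimal compactification of this variety. We call an ideal of $\mc A$ \emph{dense} if it is nonzero on every component.

Let $\omega$ be the Weil representation for the standard Hermitian space $K^m$, where $8(p-1)$ divides $m$. Consider Schwartz functions $\mu$ on $M_{m\times r}(\A_{K,f})$ with values in $O$. We ask that $\mu$ be spherical outside $S\cup\{p\}$, and that $\mu_p$ be a function on $M_{m\times r}(O_p/p^t)$. Let $\Theta$ be the span of the reductions of the theta series $\theta(\mu)$, for all such $m$ and $\mu$. It is closed under products.

\begin{lemma}\label{lemtheta}
For a cofinal set of levels $U'$, the space $\Theta$ contains a dense ideal of $\mc A$.
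\end{lemma}

\begin{proof}
Take $U'$ induced by the theta level $(n,2n)$ on $Sp_{4r}$, with $n$ highly divisible and supported on $S$. The unitary moduli space then embeds in the Siegel one. Indeed, two $O_K$-actions that are compatible with the polarization and agree modulo a large $n$ are equal, by positivity of the Rosati involution.

The theta constants of this level give a projective immersion in characteristic $p$ \cite{Mum}, and they have no common zero on the minimal compactification \cite[Ch.~V]{FC}. Their products restrict to series $\theta(\mu)$. So the graded ring of modular forms of the weights $m$ in question is finite and birational over a subring spanned by theta series.

Let $\mc A_0\subset\mc A$ be the ring of the ordinary locus. Take a homogeneous nonzerodivisor $c$ in the conductor of the above extension, and set the Hasse invariant equal to $1$. We get $c\mc A_0\subset\Theta$.

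The ring $\mc A$ is finite and generically Galois over $\mc A_0$, with group $H=GL_r(O_p/p^t)$. Fix a cusp $\gamma\in G_r(\Q_S)$ and put $y_0=\sm{1_r\\0}$. For $a\in H$, define $\mu_a$ as follows. At $p$ it is the characteristic function of the class of $y_0a$. At $S$, its translate by $\omega(\gamma)$ is the characteristic function of a small neighborhood of $y_0$.

The vector $y_0$ contributes to the expansion of $\theta(\mu_a)$ at $(\gamma,b)$ exactly when $a=b$. Every other contributing vector is longer. So the matrix of these expansions, indexed by $a,b\in H$, has nonzero determinant. Hence the $\theta(\mu_a)$ span $\mc A$ generically over the component containing $\gamma$.

A compact set of $\gamma$ meets all components at every level, so finitely many $\mu$ suffice, and we may assume that $U'$ fixes them. Thus $d\mc A\subset\sum\mc A_0\theta(\mu)$ for a nonzerodivisor $d$, and $cd\mc A\subset\Theta$.
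\end{proof}

\begin{lemma}\label{lemfrob}
If $\mc I\subset\mc A$ is a dense ideal, then $\mc J=\sum_{j\ge0}\bU^j\mc I$ contains every cusp form in $\mc A$.
\end{lemma}

\begin{proof}
By (F3), $\mc J$ is an ideal. The multiplicity of $\mc I$ at interior closed points is bounded. So for $j$ large, $\mc I$ is not contained in the $p^j$th Frobenius power of the maximal ideal of any such point. Since $\bU^j$ generates the dual of $\bV^j_*\mc O$, the ideal $\bU^j\mc I$ has no interior zero. Hence $\mc J$ contains a power of the ideal of the boundary.

If $a$ is a cusp form, then $\bV^ja$ is the $p^j$th power of a cusp form. It therefore lies in $\mc J$ for large $j$, and so does $a=\bU^j\bV^ja$.
\end{proof}

Next we choose an auxiliary form. Let $\xi$ be a character of order $\ell_0-1$ of $U(1)(\mathbb F_{\ell_0})$. Take $x\in O_K$ prime to $p$ with $x\bar x\equiv-1\pmod{\ell_0}$, and put
\[A_0=\frac{x\bar x+1}{\ell_0}1_r,\qquad\beta_0=\begin{pmatrix}A_0&x1_r\\ \bar x1_r&\ell_01_r\end{pmatrix}.\]
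Then $\beta_0>0$ and $\det\beta_0=1$. For $\ell\in S$, let $f'_\ell$ be the section on $G_{2r}$ supported on the big cell with the following Whittaker integral at $\beta=\sm{A&X\\X^*&B}$.
\begin{itemize}
\item For $\ell\ne\ell_0$, it is the characteristic function of a small neighborhood of $\beta_0$.
\item For $\ell=\ell_0$, it is $\xi(\det X/\overline{\det X})$ if $A$ and $B/\ell_0$ are integral and $X\in GL_r(O_K\otimes\Z_{\ell_0})$, and zero otherwise.
\end{itemize}
Let $\varphi'$ be the characteristic function of $M_r$. Taking $Q=\emptyset$ for the moment, let $h$ be the reduction modulo $\mf m$ of the coefficient of $\mc E(f',\varphi')$ at $A_0$. It is a form on $G_r$. It is nonzero, because only $\beta_0$ contributes to its coefficient at $\ell_01_r$.

In the second variable, $f'_{\ell_0}$ is invariant under upper unipotents with entries in $\ell_0^{-1}O_K$, and under lower unipotents with entries in $\ell_0^2O_K$. The integral Levi subgroup acts on it by $\xi\circ\det$. These groups generate a parahoric subgroup. The argument of Lemma \ref{lemsupport} shows that $h$ is cuspidal.

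Choose an eigensystem occurring in the finite-dimensional Hecke module generated by $h$. An Iwahori subgroup at $\ell_0$ has pro-order prime to $p$, so by (F2) this eigensystem lifts to a classical form with the same Iwahori type. Let $\bar\rho'$ be its residual representation. By (F4), there is an inertia element $\sigma_0$ above $\ell_0$, of pro-order prime to $p$, for which $\bar\rho'(\sigma_0)$ is a scalar of order $\ell_0-1>2r$.

We call $Q$ \emph{admissible} if $1$ is not an eigenvalue of $\bar\rho'(\Frob_{\mf q})$ for any $\mf q|Q$.

\begin{proposition}\label{proptop}
There is an integer $m_0$ such that, for every admissible $Q$, we have $\mf a_m=R$ for some $m\le m_0$.
\end{proposition}

\begin{proof}
We take a Fourier--Jacobi coefficient of index $1_m$, with $8(p-1)$ dividing $m$. Write $\beta=\sm{1_m&y\\y^*&\beta'+y^*y}$. Let $f'_\ell$ be any section on $G_{2r}$ for the character $\psi\ep^{r-m/2}$, and let $\mu_\ell$ be an integral Schwartz function of $y$. Then there is a section $f_\ell$ on $G_{2r+m}$ with
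\[W_\beta(\gamma;f_\ell)=W_{\beta'}(\gamma;f'_\ell)\,(\omega(\gamma)\mu_\ell)(y),\qquad\gamma\in G_{2r}(\Q_\ell).\]
Indeed, consider the sections compactly supported on the open orbit of the Jacobi group. Their coinvariants under the center of the Heisenberg group, twisted by the index, form the tensor product of the smaller induced representation with $\omega$ \cite{Ik}. This identification is integral, since $\ell\ne p$. At an unramified prime with $\mu_\ell$ spherical, we take $f_\ell$ supported on the integral points of the orbit, and it then inherits the equivariance of $f'_\ell$. The normalized spherical Whittaker functions satisfy the same identity.

At $S$ take for $f'$ the sections defining $h$, and at $q\in Q$ take $f_q^{\rm op}$. Take $\mu_\ell$ to be a product of functions of the first $r$ and the last $r$ columns of $y$, the first having value $1$ at $0$. At $p$ take $\varphi\sm{y\\X}=\mu_p(y)\varphi'(X)$.

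By Proposition \ref{propsiegel} (a), the coefficient of $\mc E(f,\varphi)$ at $\diag(1_m,A_0)$ is $\theta(\mu)$ times the coefficient of $\mc E(f',\varphi')$ at $A_0$. It is enough to check this on nondegenerate indices, because there are no singular forms of large weight.

For an unramified inducing character, the unramified doubling identity describes the effect of replacing the normalized spherical section at $q$ by $f_q^{\rm op}$. It applies the Hecke operator whose eigenvalue is the inverse of the standard Euler factor. So our coefficient reduces to $\theta(\mu)h_Q$, where $h_Q$ is obtained from $h$ by these operators.

On the generalized eigenspace of $\bar\rho'$, the operator at $q$ has eigenvalue $\prod_{\mf q|q}\det(1-\bar\rho'(\Frob_{\mf q}))\ne0$. Thus $h_Q\ne0$. The operators have coefficients in $\mathbb F_p$, so $h_Q$ takes only finitely many values as $Q$ varies. It does not depend on $m$.

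Let $\Tr$ be the average over $U_S$, followed by the trace with character $\bar\kappa$ over the image of $B_0$ in $GL_r(O_p/p^t)$. By (F2), $\Tr$ maps the cusp forms in $\mc A$ into $\mc S[\kappa]/\varpi$, and $\lambda\circ\Tr\ne0$ for $t$ large.

The group $G_r(\Q_S)\times M_r$ is transitive on components, because $S$ generates the class group. So by Lemma \ref{lemtheta}, for small $U'$, the products of elements of $\Theta$ with translates of $h_Q$ span a space containing a dense ideal of cusp forms. The functional $\lambda\circ\Tr$ is an eigenvector of $\bU$. By Lemma \ref{lemfrob}, it is nonzero on one such product $\theta(\mu)\cdot\gamma h_Q$.

Translate the corresponding pair $(f',\varphi')$ by $\gamma$, form $(f,\varphi)$, and apply $\Tr$ to it. The resulting function modulo $\mf m$ lifts to a $\varphi$ with the required equivariance, since $B_0$ acts freely on matrices of rank $r$. We obtain a datum for which $\mc K_m(f,\varphi)$ has a unit coefficient. The integer $m$ depends only on $h_Q$, so it is bounded.
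\end{proof}

\section{Galois representations}\label{secgal}
\subsection{Selmer complexes}
We use two kinds of Galois modules over $\Lambda_Q$. The first are the $G_K$-modules $W_j=T\otimes\psi^{-1}\ep^j$, with local quotient $W_j^-=T^-\otimes\psi^{-1}\ep^j$ at $p$. The second, which we call \emph{abelian}, are the $G_\Q$-modules $W=\nu^{-1}\ep^j\eta^e$, with $W^-=W$. Let
\[\mc W=\{W_j:0\le j<m_0\}\cup\{\nu^{-1}\ep^j\eta^e:1\le j<2m_0,\ e=0,1\}.\]
Following \cite{Ne}, put
\[C_W={\rm Cone}\Big(R\Gamma(G_\Sigma,W)\to\bigoplus_{v|p}R\Gamma(G_v,W^-)\Big)[-1].\]
Modulo $\mf m$ this complex has no $H^0$. It has no $H^3$ either, by Poitou--Tate duality, because $S\ne\emptyset$. So it is represented by free modules $C^1\to C^2$, whose ranks are bounded in terms of $\#Q$. The Euler characteristic formulas give ${\rm rank}\,C^2\ge{\rm rank}\,C^1$, with equality for $W_j$.

Let $\mf f_W$ be the ideal of maximal minors. It annihilates $H^1(C_W\otimes N)$ for every module $N$. For $W_j$ it is generated by a determinant $F_j=F_{j,Q}$. Put $\mf f=\prod_{W\in\mc W}\mf f_W$. The localization triangle shows that the image of $F_{j,Q\cup\{q\}}$ in $\Lambda_Q$ is, up to a unit, $P_{\mf q}(\psi_j)P_{\bar{\mf q}}(\psi_j)F_{j,Q}$.

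For $Q=\emptyset$ we set $\Sel^S=H^1(C_{W_0}\otimes\Lambda^\vee)$. By (H2) this is the group of classes unramified outside $S\cup\{p\}$ which vanish in $W_0^-\otimes\Lambda^\vee$ at $p$. If $F_{0,\emptyset}\neq0$, it generates the characteristic ideal of the dual of $\Sel^S$.

\subsection{Congruences with cusp forms}
Call a character $\chi$ of $\Delta_Q$ \emph{generic} if it is nonzero on
\[d_Q=(\nu_p(p)^{m_0!}-1)\prod_{\mf q|Q}t_{\mf q}.\]
Let $R=\Lambda_{\mc X}$, where $\mc X$ consists of generic characters. In this subsection, \emph{bounded} means bounded in terms of $\#Q$ and the data fixed above.

\begin{proposition}\label{propcusp}
Let $1\le m\le m_0$ and let $\mf a\subset R$ be an ideal. Let $\mc K\in\mc S_g\hat\otimes R/\mf a$ have the eigenvalues of Proposition \ref{proptower} (a), and let $J$ be its annihilator in $R$. Then $\mf f^C\subset JR_{\mf P}$ for every height one prime $\mf P$, with $C$ bounded.
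\end{proposition}

\begin{proof}
We may assume $J\subset\mf P$.

\textit{Step 1. The characters at $p$.} Fix $v|p$, and consider the characters of $\rho_m|_{G_v}$ over the residue field of $\mf P$. We claim that the three collections
\[\{\psi_j\},\qquad\{\theta_i:i\le r\},\qquad\{\theta_i:i>r\}\cup\{\psi_j'\}\]
are disjoint. We also claim that the first two together are the only collection of $g$ characters with product $\det T^+\prod\psi_j$.

In characteristic $p$, the character $\psi$ takes transcendental values on inertia. So such a collection contains all the $\psi_j$ and no $\psi_j'$, and (H2) gives both claims.

In characteristic $0$, evaluate at $p\in K_v^\times$. The $\psi_j$ and $\psi'_j$ give roots of unity. The character $\theta_i$ gives a number of absolute value $p^{h_i-1/2}$, where $h_i$ is its weight. Hence the collection contains $\theta_1,\dots,\theta_r$ and no other $\theta_i$. If it contains $b$ of the $\psi_j'$, then $\nu_p(p)^b=1$, so $b=0$ by genericity. The same values give disjointness.

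\textit{Step 2. The Hecke algebra.} Fix $k_0>2g$. Consider the classical eigenforms of (F4), at the tame level of $\mc K$, with unit $\bU_z$-eigenvalues and with the residual eigensystem of $\mc K$. Let $\TT$ be their completed Hecke algebra, including the $\bU_z$. It is reduced and Noetherian, and it carries a determinant $D$ of $G_{K,\Sigma}$ in the sense of \cite{Ch}. By (F2), the form $\mc K$ gives a continuous map $\TT\to R/J$.

Let $I$ be the kernel of $\TT\hat\otimes R\to R/J$. Let $\mc R$ be the completed local ring of $\TT\hat\otimes R$ at $(I,\mf P)$. It is reduced. The quotient $\bar{\mc R}=\mc R/I$ is the completion of $(R/J)_{\mf P}$.

At classical points, $D|_{G_v}$ factors as $D_v^+D_v^-$. These factors are interpolated over a finite extension of $\TT$. By Step 1 and Hensel's lemma, at every generic point of $\mc R$ they are the factors lifting the division into $\{\psi_j,\theta_1,\dots,\theta_r\}$ and its complement.

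Let $\mc C$ be the base change to $\mc R$ of the Cayley--Hamilton quotient of $\TT[[G_{K,\Sigma}]]$. It is a finite $\mc R$-module \cite{WE}. It has a bounded number of generators, by Shirshov's theorem, because the relevant quotient of $G_{K,\Sigma}$ has a bounded number of topological generators.

In the image of $\mc R[G_v]$, choose complementary idempotents $e_v^\pm$ for the above division, and an idempotent $e_v\le e_v^+$ for the $\psi_j$. Let $\chi_a^\pm$ be the characteristic polynomials, for $D_v^\pm$, of an element $a$ of the group algebra of $G_v$. At classical points we have $\chi_a^+(a)\,\sigma\,\chi_a^-(a)=0$ for $\sigma\in G_v$. Taking traces, this holds in the semisimple representation at each generic point of $\mc R$. With $a=e_v^+$ it reads $e_v^-\sigma e_v^+=0$.

We replace $\mc C$ by its quotient by these last relations, for both $v|p$. The generic representations still factor through $\mc C$.

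\textit{Step 3. A faithful module.} Let $O'$ be the image of $O[G_K]$ in $O^m$ under $(\ep^{-j})_{j<m}$. The three blocks of $\rho_m$ give a surjection
\[\mc C/I\mc C\longrightarrow\bar{\mc C}=(\bar{\mc R}\otimes O')\times M_{2r}(\bar{\mc R})\times(\bar{\mc R}\otimes O').\]
Let $e\in\mc C$ be an idempotent lifting $(1,0,0)$. It is conjugate to each $e_v$ by a unit mapping to $1$ in $\bar{\mc C}$. We claim that $\mc B=(1-e)\mc Ce$ is a faithful $\mc R$-module.

If not, then at some generic point the image of $e$ is a global subrepresentation of dimension $m$. Its determinant divides $D_v^+$ at both places $v|p$. This factorization is defined over a finite normal cover of a component of $\TT$, so we can specialize it to a classical point.

We obtain a summand of dimension $m$ of a representation as in (F4), with all weights greater than $k_0-g>g$ at both places. Its determinant is an algebraic Hecke character. So at a split unramified prime $q$ it has a Frobenius eigenvalue of absolute value less than $q^{-g}$. This contradicts the unitarity of the local component of a cusp form. The claim follows, and so the Fitting ideal of $\mc B/I\mc B$ over $\bar{\mc R}$ is zero.

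Let $\mf n$ be the kernel of $\mc C/I\mc C\to\bar{\mc C}$. Since $\bar{\mc C}$ is free, $\mf n$ has a bounded number of generators. Each $x\in\mf n$ satisfies $x^{2g}=0$. By Shirshov's theorem again, a bounded power of $\mf n$ vanishes.

Put $\mc B_1=(1-e)(\mf n/\mf n^2)e$. Each graded piece of $\mc B/I\mc B=(1-e)\mf ne$ is spanned by products having a factor in $\mc B_1$. So a bounded power of ${\rm Ann}(\mc B_1)$ kills $\mc B/I\mc B$, and a larger bounded power is zero in $\bar{\mc R}$. It remains to show that a bounded power of $\mf f$ kills $\mc B_1$.

\textit{Step 4. The cocycle.} Let $G_K$ act on the $\bar{\mc C}$-bimodule $\mc B_1$ by conjugation. Then $b(\sigma)=(1-e)\sigma e\cdot\sigma^{-1}$ is a cocycle. It comes by base change from a continuous cochain.

Suppose $yb$ is a coboundary, with $y\in\bar{\mc R}$. Then there is $x\in\mc B_1$ with $y(1-e)ae=ax-xa$ for all $a\in\mc C$. The right side vanishes for $a\in\mc B$, so $y\mc B_1=0$.

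The module $\mc B_1$ has a filtration of length at most $m+m^2$. Its graded pieces have the form $W_j\otimes N$ or $\psi_i'\psi_j^{-1}\otimes N$, with $i,j<m$ and trivial action on $N$. At $v|p$, the quotient $e_v^-\mc B_1$ induces on these pieces the local quotients of the previous subsection.

Replacing $e$ by $e_v$ changes $b$ by a coboundary, and $e_v^-\sigma e_v=0$ for $\sigma\in G_v$. So the class of $b$ vanishes in $H^1(G_v,e_v^-\mc B_1)$, and it comes from $H^1$ of the Selmer complex of $\mc B_1$. By d\'evissage, and Shapiro's lemma for the abelian pieces, it is killed by $\mf f^{m+m^2}$.
\end{proof}

\subsection{A uniform divisibility}
\begin{theorem}\label{thmdiv}
For admissible $Q\ne\emptyset$ there is an integer $C$, bounded in terms of $\#Q$, with the following property. For every $y\in P_S(\psi)\mf f^C$ there is $z\in\Lambda_Q$ with
\[d_Q\,y\,(y-\mc L_Qz)=0.\]
\end{theorem}

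\begin{proof}
Let $\mc X$ be the set of generic $\chi$ for which $y$ is nonzero in $\Lambda[\chi]$. We may assume it is nonempty. Put $R=\Lambda_{\mc X}$.

By Proposition \ref{proptower} (b) and (F1), each $\mc K_m(f,\varphi)$ is a cusp form modulo $\mf a_{m-1}$. So by Proposition \ref{propcusp}, at every height one prime, a bounded power of $\mf f$ carries $\mf a_m$ into $\mf a_{m-1}$. Combining this with Propositions \ref{proptop} and \ref{propbottom}, we get $y\in\mc L_QR_{\mf P}$ for all $\mf P$ of height one, for a suitable bounded $C$.

Since $y$ is a nonzerodivisor in $R$, so is $\mc L_Q$. The ring $R$ is Cohen--Macaulay, so $y\in\mc L_QR$. Finally, $d_Qy$ kills the kernel of $\Lambda_Q\to R$.
\end{proof}

\section{The exact formula}\label{secpatch}
\subsection{Patching}
Fix a nonprincipal ultrafilter on $\mathbb N$. An \emph{ultraprime} will mean a sequence $\bq=(q_n)$ of admissible primes with $q_n\to1$ in $\Z_p$. For a finite set $\bQ=(Q_n)$ of distinct ultraprimes, let $R_\bQ$ be the inverse limit over $i$ of the ultraproducts of the rings $\Lambda_{Q_n}/\mf m^i$. Then
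\[R_\bQ=O^*[[\Gamma]][[t_{\mf q}:\mf q|\bQ]],\]
where $O^*\supset O$ is a complete discrete valuation ring with uniformizer $\varpi$. Put $X_\bQ={\rm Spec}\,R_\bQ$. For $\bQ\subset\bQ'$, we view $X_\bQ$ as the subscheme of $X_{\bQ'}$ where the new variables vanish.

The elements $\mc L_Q$ and the complexes $C_W$ have limits over $R_\bQ$, which we denote by the same letters. The localization triangles and Poitou--Tate duality pass to the limit; compare \cite[\S2]{Sw}. Cohomology classes of the limit complexes give cocycles on the ultrapower $G^*$ of the Galois group. For a point $x$ of $X_\bQ$, or the generic point of a divisor, put
\[\varrho_W(x)=\dim H^1(C_W\otimes k(x)).\]
This function is upper semicontinuous, and it is positive exactly on the zero set of $\mf f_W$. We write $\varrho_j$ for $\varrho_{W_j}$.

We use the Chebotarev theorem in the following form. Let $\sigma\in G_K^*$ satisfy $\ep(\sigma)=1$, and take finitely many cocycles. Then there is a new ultraprime with a Frobenius element at which $T$, $\psi$ and these cocycles take the same values as at $\sigma$. To see this, apply the usual theorem at each index $n$, with increasing precision. Admissibility is arranged by multiplying $\sigma$ by a power of $\sigma_0$, which changes none of these values. Note also that the image of $\sigma$ in $\Delta_\bQ$ can be changed at will by inertia elements at $\bQ$, without changing $T(\sigma)$ or $\ep(\sigma)$.

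Choose an initial set $\bQ_0$, with at least two elements, such that:
\begin{enumerate}[label=(\roman*)]
\item for $\mf q|\bQ_0$, the only eigenvalue of $\Frob_{\mf q}$ on $T/\varpi$ is $-1$;
\item the Frobenius elements at the places above $S\cup\{p\}$ are linearly independent in $\Delta_{\bQ_0}/p$;
\item for each $\bq\in\bQ_0$, we have $\nu(\Frob_\bq)\ne1$ over $R_{\bQ_0\smallsetminus\{\bq\}}$.
\end{enumerate}
Condition (ii) is a matter of prescribing $p$th power residue symbols. For (iii), add a last prime which has nontrivial $\nu(\Frob)$ and modulo which the earlier ones are not $p$th powers. These conditions can be imposed by a pro-$p$ element. Multiplying it by a pro-$2$ element that acts on $T$ as $-1$ gives (i).

Let $\bQ\supset\bQ_0$. Then $d_\bQ\ne0$ by (ii), and $R_\bQ$ is a domain. So Theorem \ref{thmdiv} and \eqref{eqFE} give
\begin{equation}\label{eqlimit}
P_S(\psi)\,\mf f^C\subset(\mc L_\bQ),\qquad\big(\mc L_\bQ/P_S(\psi)\big)^\iota\sim\mc L_\bQ/P_S(\psi),
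\end{equation}
where $\sim$ denotes equality up to a unit.

We consider only sets $\bQ$ obtained from $\bQ_0$ by repeating the enlargement of the next subsection. For these, every Euler factor at a prime of $\bQ$ is nonzero over the ring in which that prime is omitted.

An \emph{$S$-divisor} is a prime divisor of a monic polynomial over $O^*$ in $\psi(\Frob_v)$, for some $v|S$, or in $\nu(\Frob_\ell)$, for some $\ell\in S$. By (ii), these divisors are pulled back from $X_{\bQ_0}$. Call a point $x$ \emph{regular for $W$} if the following hold over $k(x)$:
\begin{itemize}
\item $W^\vee(1)$ has no local invariants at the places above $S\cup\bQ$;
\item $W^-$ and $(W^+)^\vee(1)$ have no local invariants above $p$, where $W^+=\ker(W\to W^-)$;
\item some inertia element at $\bQ$ acts on $W$ by a scalar other than $1$.
\end{itemize}
Apart from the condition at $S$, these fail only in codimension at least $2$. So every prime divisor which is not an $S$-divisor is regular for all $W$.

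At a regular point, $H^1(C_W\otimes k(x))$ embeds in $H^1(G^*,W\otimes k(x))$. Likewise the dual of $H^2(C_W\otimes k(x))$ embeds in $H^1(G^*,W^\vee(1)\otimes k(x))$. We speak of \emph{Selmer classes} and \emph{dual Selmer classes}. The second space is at least as large as the first.

Finally, $W_j^\vee(1)=W_{-j}^\iota$, and the local complexes at $\bQ$ are supported in codimension $2$. So global duality gives
\begin{equation}\label{eqalgFE}
F_j/P_S(\psi_j)\sim\big(F_{-j}/P_S(\psi_{-j})\big)^\iota.
\end{equation}

\subsection{Adding two primes}
Let $Z\subset X_\bQ$ be a prime divisor which is regular for $W$, with $\varrho_W(Z)>0$.

First add an ultraprime $\bq'$ whose Frobenius acts on $T$ by $-1$. Take its image in $\Delta_\bQ$ to be a generator of inertia at a prime above $\bQ_0$, chosen so that $\nu(\Frob_{\bq'})\ne1$ generically on $Z$. Put $\bQ'=\bQ\cup\{\bq'\}$. This changes neither regularity nor any $\varrho$ at the generic point of $Z$. Put
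\[s=t_{\mf q'}\quad\text{if }W=W_j,\qquad s=(1+t_{\mf q'})(1+t_{\bar{\mf q}'})-1\quad\text{if $W$ is abelian}.\]
Let $Z'\subset X_{\bQ'}$ be a prime divisor which contains $Z$ but not $X_\bQ$. Let $x$ be the generic point of a component of $Z'\cap\{s=0\}$ containing $Z$. Then $x$ is regular for $W$. Also $t_{\bar{\mf q}'}(x)\ne0$, since otherwise $Z'$ would contain $X_\bQ$.

Choose $\sigma$ with $\ep(\sigma)=1$ and $\psi(\sigma)=1+t_{\mf q'}$. Let it act on $T$ by $\tau$ if $W=W_j$, and by $-1$ if $W$ is abelian. Let $H\subset G_K^*$ be the common kernel of $T$, $\psi$ and $\ep$. Now add an ultraprime $\bq$ with $\Frob_{\mf q}=\sigma h$ for some $h\in H$, and put $\bQ''=\bQ'\cup\{\bq\}$.

If $W=W_j$, the Euler factors of every $W_i$ at $\mf q$ and $\bar{\mf q}$ are unit multiples of $s^{2r}$ and $t_{\bar{\mf q}'}^{2r}$, and the abelian Euler factors are units at $x$. If $W$ is abelian, the Euler factors of the $W_i$ are units, and the abelian ones are unit multiples of $s$.

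\begin{lemma}\label{lemstep}
The element $h$ can be chosen so that (a)--(c) hold for every prime divisor $Z''\subset X_{\bQ''}$ containing $Z'$.
\begin{enumerate}[label=(\alph*)]
\item For all $W'$ we have $\varrho_{W'}(Z'')\le\varrho_{W'}(x)\le\varrho_{W'}(Z)$, where the middle term is computed for $\bQ'$.
\item If $\varrho_W(Z'')=\varrho_W(Z)$, then $Z''$ contains the divisor $\{s=0\}$ of $X_{\bQ'}$.
\item If $W=W_j$ and $\varrho_j(x)=1$, then $F_{j,\bQ''}$ is a regular parameter at $x$.
\end{enumerate}
Suppose moreover that $x$ has characteristic $0$, is regular for $W_j$ and $W_i$ with $i\ne j$, and satisfies $\varrho_j(x)=\varrho_i(x)=1$. Then $h$ can be chosen so that in addition:
\begin{enumerate}[label=(\alph*),start=4]
\item the elements $F_{j,\bQ''}$ and $F_{i,\bQ''}$ are regular parameters at $x$ and are not associates there.
\end{enumerate}
\end{lemma}

\begin{proof}
All Euler factors at $\bq$ are nonzero at the generic point of $Z'$, so (a) follows from semicontinuity. If $\varrho_W(x)=0$ there is nothing more to prove.

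Otherwise choose a nonzero Selmer class $b$ and a nonzero dual Selmer class $c$ at $x$. A central element of $G_K^*/H$ acts by a scalar other than $1$, so both classes restrict nontrivially to $H$. By irreducibility, their values on $H$ span $W$ and $W^\vee(1)$.

Regard $b(\sigma h)$ and $c(\sigma h)$ as elements of the coinvariants of $\sigma$, which are one-dimensional. Each vanishes at most on one coset of a subgroup of $H$ of index at least $p$. Choose $h$ so that neither vanishes.

Let $1+t$ be the scalar by which a generator of inertia at $\mf q$ acts on $W$. In the limit the tame group at $\mf q$ is abelian, and the cokernel of $\Frob_{\mf q}-1$ on $W$ is cyclic. So the local complex is the Koszul complex on $(t,e)$. Here $e=\tilde s^{2r}$ if $W=W_j$ and $e=\tilde s$ otherwise, for a parameter $\tilde s$ that restricts to $s$ on $X_{\bQ'}$.

The fiber of the map from $C_W$ to this local complex is again concentrated in degrees $1$ and $2$. It follows that $C_W$ is represented by a matrix
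\[\begin{pmatrix}A&\mathbf c\\ t\mathbf b&e\end{pmatrix}\]
with the following properties. On $X_{\bQ'}$, near $x$, the block $A$ represents the complex for $\bQ'$. On $\ker A(x)$, the row $\mathbf b$ is evaluation at $\Frob_{\mf q}$, up to sign. By the reciprocity law, the column $\mathbf c$ pairs with a dual Selmer class to give its value at $\Frob_{\mf q}$, up to a nonzero factor independent of $h$.

Thus $\mathbf c(x)$ is not in the image of $A(x)$, and $\mathbf b(x)$ is nonzero on its kernel. So $\sm{A&\mathbf c\\ \mathbf b&0}$ has kernel of dimension $\varrho_W(x)-1$ at $x$. Hence $\varrho_W<\varrho_W(x)$ at every generization of $x$ where $\tilde s=0$ and $t\ne0$. If $Z''$ does not contain $\{\tilde s=t=0\}$, then $Z''\cap\{\tilde s=0\}$ contains such a point. This proves (b).

Now let $W=W_j$ and $\varrho_j(x)=1$. Normalize $F_{j,\bQ''}$ so that it restricts to $s^{2r}t_{\bar{\mf q}'}^{2r}F_{j,\bQ'}$. Expanding the determinant gives
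\[\frac{\partial F_{j,\bQ''}}{\partial t}(x)=-\mathbf b\,{\rm adj}(A)\,\mathbf c\,(x)=a_j\,b(\sigma h)\,c(\sigma h).\]
Here $a_j\ne0$ does not depend on $h$. Indeed, ${\rm adj}(A)(x)$ is a map from the cokernel of $A(x)$ to its kernel, and it is determined by the complex for $\bQ'$ and the chosen determinant. This proves (c).

For (d), suppose the two elements are associates at $x$. Then so are $F_{j,\bQ'}$ and $F_{i,\bQ'}$. If $w$ is the ratio of the latter, then
\[a_j\,b_j(\sigma h)c_j(\sigma h)=w(x)\,a_i\,b_i(\sigma h)c_i(\sigma h),\]
where $w(x)$ does not depend on $h$.

The four modules $W_j$, $W_i$, $W_j^\vee(1)$ and $W_i^\vee(1)$ are absolutely irreducible at $x$. They are pairwise nonisomorphic, as one sees from their determinants and the inertia at $\bQ$. So the values of $(b_j,c_j,b_i,c_i)$ on $H$ form a subgroup which spans $k(x)^4$. In characteristic $0$ such a subgroup is Zariski dense. We can therefore choose $h$ so that all four values are nonzero and the displayed equation fails.
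\end{proof}

We note one consequence of (b). If $W=W_j$, if $\varrho_j(Z'')=\varrho_j(Z)$, and if $F_{i,\bQ}\ne0$, then
\begin{equation}\label{eqone}
\varrho_i(Z'')\le1.
\end{equation}
Indeed, at the generic point of $\{s=0\}$ the block $A$ for $W_i$ is invertible.

\subsection{Proof of the main conjecture}\label{ssproof}
\begin{proof}[Proof of Theorem \ref{thmB}]
\textit{Step 1. The divisor $\varpi=0$.} Apply Lemma \ref{lemstep} with $Z$, $Z'$ and $Z''$ all defined by $\varpi$. This $Z''$ does not contain $\{s=0\}$. So $\varrho_W$ drops, and no other $\varrho_{W'}$ increases. After finitely many enlargements we reach a set $\bQ_1$ for which $\mf f$, and all $F_j$ with $|j|<m_0$, are nonzero modulo $\varpi$.

By \eqref{eqlimit}, $\varpi\nmid\mc L_{\bQ_1}$. In particular $\mc F_\lambda\ne0$. From now on we consider only enlargements $\bQ$ of $\bQ_1$. For these, $\varpi$ divides neither $\mc L_\bQ$ nor any of these $F_{j,\bQ}$.

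Put $u_\bQ=\mc L_\bQ/F_{0,\bQ}$. The Euler factors cancel, so $u_{\bQ''}$ restricts to $u_{\bQ'}$, and $u_{\bQ'}$ restricts to $u_\bQ$, up to units.

In Steps 2--4, \emph{divisor} means a prime divisor which is not an $S$-divisor. If $Z$ is a divisor of $\mc L_\bQ$, then $Z'$ and $Z''$ can be chosen to be divisors of $\mc L_{\bQ'}$ and $\mc L_{\bQ''}$. Such a $Z'$ does not contain $X_\bQ$, since $\mc L_\bQ\ne0$.

\textit{Step 2. Every divisor $Z$ of $\mc L_\bQ$ has $\varrho_j(Z)>0$ for some $0\le j<m_0$.} Choose a counterexample $(\bQ,Z)$ with $\sum_{W\in\mc W}\varrho_W(Z)$ minimal. By \eqref{eqlimit}, $\varrho_W(Z)>0$ for some abelian $W$. Enlarge $\bQ$ for this $W$.

By Lemma \ref{lemstep} (a), $Z''$ is again a counterexample. By minimality and (b), it contains $\{s=0\}$, and hence $X_\bQ$. But $\mc L_{\bQ''}$ restricts on $X_\bQ$ to a unit times $\mc L_\bQ\ne0$. This is a contradiction.

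By the functional equations \eqref{eqlimit} and \eqref{eqalgFE}, every divisor of $\mc L_\bQ$ also has $\varrho_i>0$ for some $-m_0<i\le0$.

\textit{Step 3. Every divisor of $\mc L_\bQ$ divides $F_{0,\bQ}$.} Choose a counterexample with $\sum_{|j|<m_0}\varrho_j(Z)$ minimal. By Step 2, $\varrho_j(Z)$ and $\varrho_i(Z)$ are positive for some $i<0<j$. Enlarge $\bQ$ for $W_j$.

Then $Z''$ is again a counterexample, so by minimality all the inequalities in (a) are equalities for the modules in the sum. By \eqref{eqone}, $\varrho_j(x)=\varrho_i(x)=1$. Now choose $h$ again, this time as in (d). By minimality once more, the new $Z''$ divides both $F_{j,\bQ''}$ and $F_{i,\bQ''}$. It passes through $x$, and this contradicts (d).

\textit{Step 4. The function $u_\bQ$ has order $0$ along every divisor.} Choose a counterexample with $\varrho_0(Z)$ minimal. By Step 3, $\varrho_0(Z)>0$. Enlarge $\bQ$ for $W_0$. Since $u$ is compatible with restriction and the rings are factorial, we can choose $Z'$, and then $Z''$, along which $u$ has nonzero order.

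By minimality and \eqref{eqone}, $\varrho_0(x)=1$. So $F_{0,\bQ''}$ is a regular parameter at $x$ by (c). By Step 3, we have $\mc L_{\bQ''}\sim F_{0,\bQ''}^{\,a}$ in the local ring at $x$, for some $a\ge0$.

Restrict this relation to $X_{\bQ'}$. Both $\mc L_{\bQ''}$ and $F_{0,\bQ''}$ then vanish to order exactly $2r$ along $\{s=0\}$. Hence $a=1$, so $u_{\bQ''}$ is a unit at $x$. This is a contradiction.

\textit{Step 5. The $S$-divisors.} We now know that the divisor of $u_\bQ$ is supported on $S$-divisors. So the order along each of them is independent of $\bQ$. By the functional equations, this divisor is $\iota$-invariant. Suppose that $Z$ occurs in it.

If $Z$ is regular for every $W\in\mc W$, then we can enlarge $\bQ$ as in Step 1 until $\mf f$ is generically the unit ideal on $Z$. By \eqref{eqlimit}, both $\mc L_\bQ$ and $F_{0,\bQ}$ are then units there. So $Z$ is irregular for some $W\in\mc W$, and the same holds for $Z^\iota$.

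An irregular $S$-divisor has the form $\psi(\gamma)=c$ with $c\equiv1\pmod\varpi$, where $\gamma$ is $\Frob_v$, or $\Frob_v\Frob_{\bar v}$ for a split prime. It is of one of two kinds:
\begin{itemize}
\item $\gamma=\Frob_v$ and $c=(\alpha q_v^j)^{-1}$, with $\alpha$ an eigenvalue on $V^{I_v}$ and $j\ge0$;
\item it is defined by $\nu(\Frob_\ell)\ell^j=\pm1$, with $j\ge0$.
\end{itemize}
In the first case $|c|\le q_v^{r-j}$. In the second $|c|\le1$, with equality only if $c=1$.

Both $c$ and $c^{-1}$ must occur in this list. If one of them is of the first kind, then its index satisfies $j\le2r$, and (H4) gives $c=1$. If both are of the second kind, then again $c=1$.

So $Z$ passes through the trivial character. By purity $P_S(1)\ne0$, so $Z$ is regular for $W_0$. Hence $Z$ does not divide $F_{0,\bQ}$ for large $\bQ$. It does not divide $\mc L_{\bQ_0}$ either, by \eqref{eqinterp}, condition (i) and the hypothesis $L(V/K,0)\ne0$. The Euler factors added afterwards are units or powers of the new variables, so $Z$ does not divide $\mc L_\bQ$. This is a contradiction.

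Thus $u_{\bQ_1}$ is a unit. Remove the ultraprimes in the reverse of the order in which they were added. The Euler factors cancelled at each stage are nonzero, and those at $\bQ_0$ are units. We obtain $\mc L^S\sim F_{0,\emptyset}$ in $O^*[[\Gamma]]$, and hence in $\Lambda$. Both are nonzero, since $\mc L^S(1)\neq0$.
\end{proof}

\subsection{The central value and symmetric powers}
\begin{proof}[Proof of Theorem \ref{thmA}]
Evaluate Theorem \ref{thmB} at the trivial character. Let $a_i$ be the crystalline eigenvalue of $\theta_i$. Then \eqref{eqinterp} reads
\[\mc L^S(1)=\prod_{v|p}\prod_{i>r}(1-a_i)^2\cdot P_S(1)\,\frac{L(V/K,0)}{\Omega},\]
and the first factor is a unit by (H2).

Put $A=V/T$ and $A^\pm=V^\pm/T^\pm$. The valuation of $F_{0,\emptyset}(1)$ is the length of $H^1$ of the Selmer complex of $A$. By (H2), $H^0(K_v,A^-)=0$ and $H^2(K_v,T^+)=0$ for $v|p$. So this $H^1$ is the group $\Sel^S(A)$ of classes which are unramified outside $S\cup\{p\}$ and come from $H^1(K_v,V^+)$ at $p$. By purity, the image of $H^1(K_v,V^+)$ in $H^1(K_v,V)$ is $H^1_f(K_v,V)$.

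For $v|S$ we have $H^1(K_v,V)=0$. Since $\Sel^S(A)$ has finite length and $T/\varpi$ is irreducible, $H^1_f(K,T)=0$. Poitou--Tate duality therefore gives an exact sequence
\[0\to H^1_f(K,A)\to\Sel^S(A)\to\bigoplus_{v|S}H^1(K_v,A)\to0.\]
By the local Euler characteristic formula, $H^1(K_v,A)$ has the same length as $H^0(K_v,A)$. The divisible part of $A^{I_v}$ contributes $\ord_\varpi P_v(1)$ to this length. The quotient by it is $H^1(I_v,T)_{\rm tors}$, which contributes $c_v$. Cancelling $P_S(1)$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
The symmetric power is automorphic and cuspidal by \cite{NT}. The group $SL_2(\Z_p)$ is perfect, so it lies in the image of $G_{K(\mu_{p^\infty})}$. Since $p>2r$, it acts absolutely irreducibly on $T/\varpi$, and $-1$ and $\sm{1&1\\0&1}$ give (H3).

The ratios of the products in (H2) are given on inertia by $\bar\ep^{\,j(k-1)}$ with $1\le j\le r^2$. These are nontrivial because $p-1>r^2(k-1)$. For the same reason $\bar\theta_i$ is ramified for $i>r$, unless $k=2$ and $i=r+1$. In that case it sends arithmetic Frobenius to $a_p(F)$. So (H2) holds.
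\end{proof}

\end{document}
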